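# COHERENCE OF MAPPING TORI OF HYPERBOLIC GROUPS

Claude

*Autonomous unpublished manuscript*

It is proved that the mapping torus of any injective endomorphism of a coherent hyperbolic group is coherent. For automorphisms, this settles a conjecture of Wise, previously known under the weak Atiyah conjecture. We also prove a conjecture of Jaikin-Zapirain, Linton and Sánchez-Peralta on one-relator products with torsion. Both results follow from a finiteness theorem for two-dimensional complexes without square-summable 2-cycles.

*MSC:* 20F65, 20F67, 20E06, 20J05.

## 0. Introduction

A group is *coherent* if its finitely generated subgroups are finitely presented. The *mapping torus* of an injective endomorphism $\varphi$ of a group $H$ is given by the relative presentation
$$
\widetilde H=\langle H,t\mid h^t=\varphi(h)\ \ (h\in H)\rangle .
$$

**Feighn–Handel theorem** [FH99]. *If $H$ is free, then $\widetilde H$ is coherent.*

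Wise conjectured that $H\rtimes\mathbb Z$ is coherent for every coherent hyperbolic group $H$ [Wi20, Conjecture 7.4]. The strongest earlier result known to us is due to Jaikin-Zapirain, Linton and Sánchez-Peralta [JLS25, Theorem 1.4]. They obtained this conclusion when $H\rtimes\mathbb Z$ satisfies the *weak Atiyah conjecture*, that is, when the von Neumann ranks of matrices over its group algebra have a common denominator. This property is not known for hyperbolic groups in general. We need neither this assumption nor the surjectivity of $\varphi$.

**Theorem 1.** *If $H$ is a coherent hyperbolic group and $\varphi$ is an injective endomorphism of $H$, then $\widetilde H$ is coherent.*

The difficulty lies in groups with infinitely many ends. For this part of the problem, hyperbolicity plays no role.

**Theorem 2.** *Let $H$ be a coherent group whose finite subgroups have bounded order. Suppose that $H$ acts on a tree without inversions and with finite edge stabilisers, and that an injective endomorphism $\varphi$ takes each vertex stabiliser into a vertex stabiliser. Then $\widetilde H$ is coherent if and only if all the subgroups*
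$$
\langle H_v,\gamma\rangle,\qquad\text{where $v$ is a vertex},\quad \gamma\in t^kH,\quad k\ge1,\quad H_v^\gamma\subseteq H_v, \tag{1}
$$
*are coherent.*

The same obstacle arose in [JLS25] for one-relator products. The next statement was proved there when the relator is not a proper power, and was conjectured for proper powers [JLS25, §1.1].

**Theorem 3.** *Let $G_1$ and $G_2$ be locally indicable groups, and let $w\in G_1*G_2$ be a cyclically reduced word of length at least two. Then each finitely generated subgroup of $(G_1*G_2)/\langle\!\langle w\rangle\!\rangle$ meets $G_1$ and $G_2$ in finitely generated subgroups.*

To state the common source of these results, we need two definitions. A *complex* is a $\Delta$-complex of dimension at most two. Thus the vertices of each edge and triangle are ordered. Maps and group actions are required to preserve dimensions of cells and to commute with taking faces. A polygonal complex becomes a complex in this sense after barycentric subdivision.

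Let a group act on a complex with finite edge stabilisers. Given finitely many orbits of triangles, each edge is a face of boundedly many triangles from these orbits. So the boundary operator is bounded on the square-summable chains supported on them. We call the complex *nonsingular* if zero is the only square-summable 2-cycle supported on finitely many orbits. For the complex of a relative presentation, this means that the rows of the Fox matrix are independent over $\ell^2$.

**Theorem 4.** *Let a finitely generated group $A$ act with finite edge stabilisers on a simply connected nonsingular complex. Suppose that the finite subgroups of the vertex stabilisers have bounded order. Then*

1) *all vertex stabilisers are finitely generated;*

2) *if all vertex stabilisers are of type $\mathrm{FP}_2(\mathbb Q)$, then so is $A$.*

The number of orbits of cells may be infinite. The closest earlier statement is [JLS25, Theorem 1.2]. It treats group pairs of cohomological dimension two rather than actual complexes, but it assumes the weak Atiyah conjecture.

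One step in the proof of Theorem 4 loosely resembles a device from Klyachko's paper [Kl07]. There, a relator in several unknowns is lifted to the free central extension of a one-relator group, where it becomes unimodular, and the unique product property controls its translates. We also lift relators to an extension with torsion-free abelian kernel, namely to $\ell^2(A)\rtimes A$. We repeat this until an $L^2$-Betti number is realised as an Euler characteristic, which makes the Atiyah conjecture unnecessary. The translates are controlled by their lowest nonzero moment (Lemma 2). The theorems of [Kl07] are not needed.

Several ingredients are borrowed. Repeated lifting is the tower method of Papakyriakopoulos and Howie [Ho81]; see [HM14] for equivariant towers. Lemma 2 is an $\ell^2$-analogue of a lemma of Adams on abelian coverings [Ad55]. The choice of an extremal complex goes back to [FH99] and [Wi22]. The plan of first proving $\mathrm{FP}_2$ by $L^2$-methods is due to Jaikin-Zapirain and Linton, and we use their result on the remaining step.

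**Promotion theorem** [JL25, Theorem 1.3]. *If a group acts on a tree with coherent vertex stabilisers, then its subgroups of type $\mathrm{FP}_2(\mathbb Q)$ are finitely presented.*

**Notation.** We write $x^y=y^{-1}xy$, and $A_x$ for the stabiliser of $x$ in $A$. The symbol $\dim$ means the von Neumann dimension of a Hilbert module [Lü02, Chapter 1]. We use the following properties.

- Only the zero module has dimension zero.
- For a bounded equivariant operator, the dimension of the domain is the sum of the dimensions of the kernel and of the closure of the image.
- $\dim\ell^2(A/B)=1/|B|$ if $B$ is finite.
- Restriction to a subgroup of finite index $n$ multiplies dimensions by $n$.

## 1. Proof of Theorem 1

We derive Theorem 1 from Theorem 2. Coherence passes to overgroups of finite index. Also, a group acting on a tree with coherent vertex stabilisers and virtually polycyclic edge stabilisers is coherent ([KS70], [KS71]).

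The one-ended case is a routine application of the JSJ decomposition, which is also used in [JLS25].

**Lemma 1.** *If $V$ is a one-ended coherent hyperbolic group, then every group $E=V\rtimes\mathbb Z$ is coherent.*

*Proof.* **Case 1:** $V$ is virtually a closed surface group. Choose a characteristic surface subgroup of finite index in $V$. It shows that $E$ is virtually the fundamental group of a surface bundle over the circle. Such groups are coherent [Sc73].

**Case 2:** $V$ is not virtually a closed surface group. By [Bo98], $V$ acts cocompactly on a canonical tree with two-ended edge stabilisers. Each vertex stabiliser $V_u$ is either finitely generated and virtually free, or *rigid*. A rigid $V_u$ has only finitely many outer automorphisms preserving the set of conjugacy classes of incident edge groups (see [Le05]).

Since the tree is canonical, the action extends to $E$. The edge stabilisers in $E$ are virtually polycyclic, and $E_u/V_u$ embeds in $\mathbb Z$. It remains to check that each $E_u$ is coherent, and we may assume that $E_u=V_u\rtimes\mathbb Z$.

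If $V_u$ is virtually free, then $E_u$ is virtually free-by-cyclic, and the Feighn–Handel theorem applies. If $V_u$ is rigid, then $E_u$ has finite image in $\operatorname{Out}(V_u)$, so it contains $V_u\times\mathbb Z$ with finite index. A finitely generated subgroup of this product has a cyclic normal subgroup whose quotient embeds in $V_u$. Hence it is finitely presented. $\square$

Now let $H$ be as in Theorem 1. Its finite subgroups have bounded order. By Dunwoody's theorem [Du85], $H$ acts without inversions on a tree with finite edge stabilisers and with finite or one-ended vertex stabilisers. The vertex stabilisers are quasiconvex, hence hyperbolic. Each group $\varphi(H_v)\cong H_v$ is finite or one-ended, so it fixes a vertex. Thus Theorem 2 applies.

Consider a subgroup (1). We claim that $H_v^\gamma=H_v$. This is clear if $H_v$ is finite, so let $H_v$ be one-ended.

If $\varphi$ is an automorphism, then $\gamma H_v\gamma^{-1}$ is a one-ended subgroup of $H$ containing $H_v$. It fixes a vertex, and this vertex is $v$, because the infinite group $H_v$ fixes no edge. So $\gamma H_v\gamma^{-1}=H_v$. For general $\varphi$, we use the fact that injective endomorphisms of one-ended hyperbolic groups are surjective ([Se97] in the torsion-free case, [Mo13] in general).

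Therefore $\langle H_v,\gamma\rangle=H_v\rtimes\mathbb Z$. This group is either virtually cyclic or coherent by Lemma 1, and Theorem 1 follows.

## 2. Proof of Theorem 2

Necessity is clear. For sufficiency, we construct a complex to which Theorem 4 applies.

Put $\Gamma=\widetilde H$, and let $\varepsilon\colon\Gamma\to\mathbb Z$ be the exponent sum of $t$. Each finite subgroup of $\Gamma$ lies in $\ker\varepsilon=\bigcup_n t^nHt^{-n}$, so these subgroups have bounded order.

**The complex.** Let $T$ be the given tree, with its edges oriented invariantly. The assumption on $\varphi$ provides a map $f\colon T\to T$ such that $f(hx)=\varphi(h)f(x)$. It takes vertices to vertices and edges to geodesic paths, possibly of length zero.

On the forest $\mathbf T=\Gamma\times_HT$, define a $\Gamma$-equivariant map by
$$
\mathbf f[\gamma,x]=[\gamma t,f(x)].
$$
Call $\varepsilon(\gamma)$ the *level* of $[\gamma,x]$. The map $\mathbf f$ raises levels by one. The space
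$$
(\mathbf T\times[0,1])\big/\big((x,1)\sim(\mathbf fx,0)\big)
$$
is a tree of contractible spaces over the Bass–Serre tree of the HNN extension $\Gamma$. Hence it is contractible.

The segments $\{x\}\times[0,1]$, where $x$ is a vertex, form a forest, because exactly one of them leads upwards from each vertex. Collapse each component of this forest to a point. We obtain a simply connected polygonal complex $X$. Its edges are the edges $e$ of $\mathbf T$, and for each $e$ it has one polygon with boundary $e-\mathbf f_*e$. Edges and polygons have finite stabilisers.

**Nonsingularity.** We use Lück's argument [Lü94]. Let $S$ be a finite union of orbits of polygons, let $s=\dim_\Gamma\ell^2(S)$, and let $\mathcal Z\subseteq\ell^2(S)$ be the space of cycles. A cycle satisfies $z=\mathbf f_*z$, so its part at any level determines its part at the next level.

Hence restriction to the levels divisible by $n$ is injective on $\mathcal Z$. This restriction is equivariant under $\Gamma_n=\varepsilon^{-1}(n\mathbb Z)$, and its target has dimension $s$ over $\Gamma_n$. Therefore
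$$
n\dim_\Gamma\mathcal Z=\dim_{\Gamma_n}\mathcal Z\le s\qquad\text{for all }n,
$$
and $\mathcal Z=0$. Every 2-cycle of the barycentric subdivision comes from a cycle of polygons. So the subdivision is nonsingular, for $\Gamma$ and hence for each of its subgroups. Its new vertices have finite stabilisers.

**Vertex stabilisers.** Let a finitely generated subgroup $B\le\Gamma$ preserve a collapsed component. Choose a vertex $x$ of this component and put $x_n=\mathbf f^nx$. For each $b\in B$, the upward rays from $x$ and $bx$ merge. Thus
$$
bx_n=x_{n+\varepsilon(b)}\qquad\text{for all large }n.
$$
If $\varepsilon(B)=0$, then $B$ fixes some $x_n$ and is conjugate into $H$.

Otherwise, $B$ is generated by an element $\gamma$ with $\varepsilon(\gamma)=k>0$ and finitely many elements of $\ker\varepsilon$. For large $n$, the latter elements fix $y=x_n$, while $\gamma y=\mathbf f^ky$. After conjugating $B$, we may assume that $y=[1,v]$, so that $\Gamma_y=H_v$. Then $\gamma\in t^kH$. Since $H_v$ fixes $\mathbf f^ky=\gamma y$, we have $H_v^\gamma\subseteq H_v$. Thus $B$ lies in a subgroup (1).

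In both cases $B$ is finitely presented. So all vertex stabilisers of $X$ are coherent.

By Theorem 4, each finitely generated subgroup of $\Gamma$ is of type $\mathrm{FP}_2(\mathbb Q)$. The vertex stabilisers of the Bass–Serre tree of $\Gamma$ are conjugates of the coherent group $H$, so the promotion theorem completes the proof.

## 3. Proof of Theorem 3

Write $w=u^m$, where $u$ is not a proper power, and put
$$
\Gamma=(G_1*G_2)/\langle\!\langle u^m\rangle\!\rangle,\qquad Q=(G_1*G_2)/\langle\!\langle u\rangle\!\rangle .
$$
Without changing $\Gamma$, we may assume that $m$ is the order of $u$ in $\Gamma$. Let $p_0=1,p_1,\dots,p_{2n-1}$ be the proper prefixes of $u$.

By theorems of Brodskii and Howie ([Br84], [Ho81], [Ho82]), the factors embed in $Q$, the elements $p_j$ have distinct images in $Q$, and $Q$ is locally indicable. In particular, $Q$ has a left-invariant order. Write $\bar g$ for the image of $g\in\Gamma$ in $Q$.

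Consider the graph with vertices $\Gamma/G_1\sqcup\Gamma/G_2$ and with an edge $g$ from $gG_1$ to $gG_2$ for each $g\in\Gamma$. Its fundamental group is $\langle\!\langle u^m\rangle\!\rangle$. For each coset $g\langle u\rangle$, attach a polygon along the closed path with edges $gu^ip_j$. The resulting complex $X$ is simply connected. In its barycentric subdivision, edge stabilisers are trivial. Vertex stabilisers are trivial or conjugate to $G_1$, $G_2$ or $\langle u\rangle$, so their finite subgroups have order at most $m$.

By part 1) of Theorem 4, it suffices to prove that $X$ is nonsingular. A square-summable 2-cycle gives an element $z\in\ell^2(\Gamma)$, constant on the cosets $g\langle u\rangle$, such that
$$
zD=0,\qquad\text{where }D=\sum_j(-1)^jp_j .
$$
We show that right multiplication by $D$ is injective. This is a case of a theorem of Linnell [Li92], and we include a short proof.

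After multiplying $D$ on the left by a suitable $\pm p_j^{-1}$, we may assume that $D=1+\sum\pm q_j$ with all $\bar q_j>1$. Let $\mathcal M$ be the closed span of $\{gD\mid\bar g>1\}$, and let $\eta$ be the component of $D$ orthogonal to $\mathcal M$.

If $\bar g>1$, then $g\eta\in\mathcal M$. Hence $g\eta\perp h\eta$ whenever $\bar g\ne\bar h$. Moreover, the restriction of $\eta$ to $\ker(\Gamma\to Q)$ is the basis vector $1$. These two facts give
$$
\|x\eta\|\ge\|x\|\qquad(x\in\mathbb C\Gamma).
$$
So $x\eta\mapsto x$ extends to a bounded equivariant operator with dense image from a submodule of $\overline{\mathbb C\Gamma D}$ to $\ell^2(\Gamma)$. Therefore $\dim\overline{\mathbb C\Gamma D}=1$, and the kernel of right multiplication by $D$ is zero, as required.

## 4. Proof of Theorem 4

Denote the complex by $X$. We may assume that $A$ is infinite. Let $N$ be a common multiple of the orders of the finite subgroups of vertex stabilisers.

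Call an $A$-complex $K$ a *model* if it is connected, has finitely many orbits of cells, and is equipped with an equivariant map $K\to X$. Edges and triangles of a model have finite stabilisers, and the order of each finite cell stabiliser divides $N$. Under an equivariant map of models, each edge and each triangle has boundedly many preimages.

Let $C^i(K)$ be the space of equivariant functions from the $i$-cells of $K$ to $\ell^2(A)$. It is a Hilbert module under the right regular action, and
$$
\dim C^i(K)=\sum_\sigma\frac1{|A_\sigma|}\in\frac1N\mathbb Z,
$$
where $\sigma$ runs over orbit representatives and $1/\infty=0$. Let $Z^1(K)\subseteq C^1(K)$ be the space of cocycles. The coboundary $d$ is injective on $C^0(K)$, because $K$ is connected and $\ell^2(A)$ has no nonzero invariant vectors. Thus
$$
b(K):=\dim Z^1(K)-\dim C^0(K)\ge0 .
$$

For $i=1,2$, evaluation at $1\in A$ identifies $C^i(K)$ with the space of square-summable scalar cochains. Hence $K$ is nonsingular exactly when $d\colon C^1(K)\to C^2(K)$ has dense image. For a nonsingular model we therefore have
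$$
b(K)=\dim C^1(K)-\dim C^2(K)-\dim C^0(K)\in\frac1N\mathbb Z. \tag{2}
$$

We write $o(\sigma)$ for the initial vertex of a cell $\sigma$.

**Lemma 2.** *Let $p\colon L'\to L$ be an equivariant map of models, and let $F\in C^0(L')$. Suppose that*

a) *$dF(e)$ depends only on $p(e)$;*

b) *$F(o(\tau))\ne F(o(\tau'))$ for any distinct triangles $\tau,\tau'$ with $p(\tau)=p(\tau')$.*

*If $L$ is nonsingular, then so is $L'$.*

*Proof.* Let $z\ne0$ be a square-summable 2-cycle on $L'$. For a triangle $\sigma$ of $L$ and $k\ge0$, define the moment
$$
z_k(\sigma)=\sum_{p(\tau)=\sigma}z(\tau)\,F(o(\tau))^{\otimes k}\in\ell^2(A)^{\otimes k}.
$$
The function $F$ is bounded, and the number of summands is bounded. So each $z_k$ is a square-summable chain with values in a Hilbert space.

Choose $\sigma$ such that $z$ is not identically zero over it. By b), some bounded linear functional $\lambda$ takes distinct values on the vectors $F(o(\tau))$ with $p(\tau)=\sigma$. By the Vandermonde determinant,
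$$
\lambda^{\otimes k}\big(z_k(\sigma)\big)=\sum_{p(\tau)=\sigma}z(\tau)\,\lambda\big(F(o(\tau))\big)^k
$$
is nonzero for some $k$. Thus not all the chains $z_k$ vanish. Take the least $k$ with $z_k\ne0$.

Since all lower moments vanish, expanding the tensor power gives
$$
\sum_{p(\tau)=\sigma}z(\tau)\big(F(o(\tau))+a\big)^{\otimes k}=z_k(\sigma) \tag{3}
$$
for all $\sigma$ and all $a\in\ell^2(A)$.

Let $\partial_i\tau$ be the $i$-th face of $\tau$. By a), the difference $F(o(\partial_i\tau))-F(o(\tau))$ depends only on $i$ and $p(\tau)$. So, by (3), for each edge $e$ of $L$,
$$
\begin{aligned}
(\partial z_k)(e)
&=\sum_{i=0}^2(-1)^i\sum_{\tau:\ p(\partial_i\tau)=e}z(\tau)\,F(o(\partial_i\tau))^{\otimes k}\\
&=\sum_{p(e')=e}(\partial z)(e')\,F(o(e'))^{\otimes k}=0 .
\end{aligned}
$$
Pairing $z_k$ with a suitable fixed vector gives a nonzero square-summable scalar 2-cycle on $L$. This is a contradiction. $\square$

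**Lemma 3.** *For every model $K'$, the map $K'\to X$ factors as $K'\xrightarrow{q}L\to X$, where $L$ is a nonsingular model with the following property: if $\alpha\in Z^1(L)$ and $q^*\alpha\in dC^0(K')$, then $\alpha\in dC^0(L)$.*

*Proof.* Consider the factorisations in which $q$ is surjective and $L$ is a nonsingular model. The image of $K'$ in $X$ provides one. The numbers $\dim C^1(L)$ lie in $\frac1N\mathbb Z$ and do not exceed $\dim C^1(K')$. Choose a factorisation for which this number is largest.

We may also assume that $q$ identifies vertices only when its identifications of edges force this. To arrange it, replace the vertex set of $L$ with that of $K'$, modulo the equivalence generated by identifying corresponding ends of edges with equal images. The edges and triangles of $L$ do not change, so neither nonsingularity nor maximality is affected.

Suppose that $q^*\alpha=dF$. Let $L'$ be the quotient of $K'$ in which two cells are identified when they have the same image in $L$ and the same value of $F$ at their initial vertices. Since $dF=q^*\alpha$, the values of $F$ then agree at all corresponding vertices. So $L'$ is a well-defined model, and $F$ descends to it. (In other words, $\alpha$ defines a covering of $L$ on which $\ell^2(A)\rtimes A$ acts, and $L'$ is the image of a lift of $K'$ to this covering.)

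The surjection $p\colon L'\to L$ satisfies the conditions of Lemma 2, so $L'$ is nonsingular. Summing over orbit representatives of the edges of $L$, we have
$$
\dim C^1(L')=\sum_e\frac{|p^{-1}(e)|}{|A_e|}.
$$
By maximality, $p$ is bijective on edges. Hence $F$ agrees at corresponding ends of any two edges with the same image in $L$. By our assumption on vertices, $F=q^*F_0$ for some $F_0\in C^0(L)$. Since $q$ is surjective, $\alpha=dF_0$. $\square$

**Lemma 4.** *For each vertex $v$ of $X$, there is a model $K$, with image $X_1\subseteq X$, such that*

a) *$K$ has a vertex over $v$ with stabiliser $A_v$;*

b) *the map $H_1(K;\mathbb Q)\to H_1(X_1;\mathbb Q)$ is zero.*

*Proof.* Join $v$ by paths to its translates under a finite generating set of $A$. The translates of these paths form a nonsingular model satisfying a). By (2), among all nonsingular models satisfying a), there is one with the least value of $b$. Call it $K$.

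Let $c$ be a closed edge path in $K$, regarded as a map from a subdivided circle $S$. By van Kampen's lemma, $S\to K\to X$ factors as $S\to D\to X$, where $D$ is a finite simply connected complex. Let $K'$ be the pushout of
$$
K\longleftarrow A\times S\longrightarrow A\times D .
$$
This is a model. Apply Lemma 3 to it, and let $j\colon K\to L$ be the resulting map. The model $L$ satisfies a), so $b(L)\ge b(K)$.

Put $Z_c=\{\beta\in Z^1(K)\mid\beta(c)=0\}$. Since $j(c)$ is null-homotopic, we have a bounded equivariant operator
$$
\Theta\colon Z^1(L)\oplus C^0(K)\to Z_c,\qquad\Theta(\alpha,F)=j^*\alpha-dF .
$$

Suppose that $\Theta(\alpha,F)=0$. The pullback of $\alpha$ to $D$ has a primitive. As $S$ is connected, this primitive can be chosen to agree with $F$ on $S$. Its translates, together with $F$, define an element of $C^0(K')$ with coboundary $q^*\alpha$. By Lemma 3, $\alpha=dF_0$ with $F_0\in C^0(L)$. Then $F=j^*F_0$, because $d$ is injective on $C^0(K)$.

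Thus $\ker\Theta$ is an image of $C^0(L)$, and
$$
\dim Z^1(L)+\dim C^0(K)\le\dim Z_c+\dim C^0(L).
$$
It follows that
$$
b(K)\le b(L)\le\dim Z_c-\dim C^0(K)\le b(K).
$$
Hence $Z_c=Z^1(K)$. So the chain $c$ is orthogonal to all square-summable scalar cocycles on $K$, and therefore lies in the closure of the boundaries of square-summable 2-chains.

For a model $Y$, write $\ell^2_2(Y)$ for its space of square-summable 2-chains. The map $K\to X_1$ is bounded on square-summable 1-chains and 2-chains. So the image $\bar c$ of $c$ belongs to
$$
\mathcal B=\overline{\partial\,\ell^2_2(X_1)}.
$$
Since $X$ is simply connected, $\bar c=\partial y$ for a finite rational 2-chain $y$. Choose a model $X_2\subseteq X$ containing $X_1$ and the support of $y$. The operator $\partial$ is injective on $\ell^2_2(X_2)$. Hence the preimage of $\mathcal B$ in this space has dimension at most
$$
\dim\mathcal B\le\dim\ell^2_2(X_1).
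$$
This preimage contains $\ell^2_2(X_1)$, so the two coincide. Therefore $y$ is supported in $X_1$, which proves b). $\square$

We now finish the proof by means of the Bieri–Eckmann criterion (see [Bi81, §1]). For a set $I$, consider the right module $\Pi=(\mathbb QA)^I$ and, for each left $\mathbb QA$-module $M$, the natural map
$$
\mu_M\colon\Pi\otimes_{\mathbb QA}M\to M^I .
$$
We use three standard facts.

- A finitely generated module $M$ is finitely presented if and only if $\mu_M$ is injective for all $I$.
- The finitely generated group $A$ is of type $\mathrm{FP}_2(\mathbb Q)$ if and only if $H_1(A;\Pi)=0$ for all $I$.
- If $B\le A$ is of type $\mathrm{FP}_2(\mathbb Q)$, then $H_1(B;\Pi)=H_1(B;\mathbb QA)^I=0$.

Fix a vertex $v$, and take $K$ and $X_1$ from Lemma 4. Let $C_i$ denote finite rational chains, and put $W(Y)=\ker(C_0(Y)\to\mathbb Q)$. As $K$ is connected, $W(K)$ is the quotient of $C_1(K)$ by the cycles. By Lemma 4, the map $W(K)\to W(X_1)$ factors through
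$$
P=C_1(X_1)/\partial C_2(X_1).
$$
The module $P$ is finitely presented, because $C_1(X_1)$ and $C_2(X_1)$ are finitely generated and projective. So $\mu_P$ is injective, and hence
$$
\text{every element of }\ker\mu_{W(K)}\text{ has zero image in }\Pi\otimes W(X_1). \tag{4}
$$

**Part 1).** By Lemma 4, the module $M=\mathbb Q[A/A_v]$ is a direct summand of $C_0(K)$ which maps isomorphically onto a direct summand of $C_0(X_1)$. Let $\xi\in\ker\mu_M$, and regard it as an element of $\Pi\otimes C_0(K)$.

The trivial module $\mathbb Q$ is finitely presented, so $\xi$ has zero image in $\Pi\otimes\mathbb Q$. Thus $\xi$ comes from some $\xi'\in\Pi\otimes W(K)$. Since $W(K)^I$ embeds in $C_0(K)^I$, we have $\xi'\in\ker\mu_{W(K)}$. By (4), $\xi$ vanishes in $\Pi\otimes C_0(X_1)$, and so $\xi=0$.

Therefore $M$ is finitely presented. This means that the left ideal generated by all $a-1$ with $a\in A_v$ is generated by finitely many such elements. The corresponding elements $a$ generate a subgroup $B\le A_v$ for which $\mathbb Q[A/B]\to\mathbb Q[A/A_v]$ is bijective. Hence $B=A_v$.

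**Part 2).** Let $\xi\in H_1(A;\Pi)=\operatorname{Tor}_1^{\mathbb QA}(\Pi,\mathbb Q)$. Its image in $\Pi\otimes W(K)$ under the connecting homomorphism vanishes in $\Pi\otimes C_0(K)$, and so lies in $\ker\mu_{W(K)}$. By (4) and naturality, the connecting homomorphism for $X_1$ takes $\xi$ to zero. Hence $\xi$ comes from
$$
\operatorname{Tor}_1^{\mathbb QA}\big(\Pi,C_0(X_1)\big)=\bigoplus_xH_1(A_x;\Pi),
$$
where $x$ runs over orbit representatives of the vertices of $X_1$. This sum is zero, because the groups $A_x$ are of type $\mathrm{FP}_2(\mathbb Q)$. Thus $H_1(A;\Pi)=0$ for all $I$, and $A$ is of type $\mathrm{FP}_2(\mathbb Q)$. This completes the proof of Theorem 4.
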